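\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}

\title{On the validity of Smoluchowski's equation for spheres\\ coalescing in a shear flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
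We consider a Poisson distribution of spheres which are transported by a planar linear flow and merge when they touch. We prove that this infinite deterministic system is globally well posed at small positive volume fraction $\phi$, and we determine its kinetic limit $\phi\to0$ for all times. In the simple shear flow the limit is \emph{not} given by Smoluchowski's equation. It is a correlated system of coalescing discs, in which clusters of $k$ particles are, at early times, rarer than predicted by a factor exponentially small in $k$. For the flows $(x_3,0,\alpha x_1)$ with $\alpha\to0$, we prove that Smoluchowski's equation with the shear kernel holds in the limit if and only if $\alpha/\phi^2\to+\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is a dilute suspension of spheres which follow a laminar flow and coalesce on contact. All the particles move, all of them grow, and the only randomness is in the initial configuration. We ask which law governs the distribution of sizes when the volume fraction tends to zero.

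\bigskip

The classical answer is due to Smoluchowski \cite{Sm}, see also \cite{F}. Let $v=r^3$ measure the volume of a sphere of radius $r$. If the particles are uncorrelated, their size distribution solves
\begin{equation}\label{smol}
\partial_tf(v,t)=\frac12\int_0^vK(v-w,w)f(v-w,t)f(w,t)\,dw-f(v,t)\int_0^\infty K(v,w)f(w,t)\,dw,
\end{equation}
and for the simple shear flow $(x_3,0,0)$ the kernel is
\begin{equation}\label{kernel}
K_0(v,w)=\tfrac43\big(v^{\frac13}+w^{\frac13}\big)^3 .
\end{equation}
Nota and Vel\'azquez \cite{NV} formulated this prediction as a limit of Boltzmann--Grad type. The volume fraction is of order $\phi$, the shear rate is $1/\phi$, and \eqref{smol}--\eqref{kernel} is expected as $\phi\to0$. They then solved the linear version of the problem, in which one tagged particle absorbs fixed obstacles. For that model they derived a linear kinetic equation and proved global well-posedness at small $\phi>0$.

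\bigskip

Here we treat the nonlinear problem, for the velocity fields
\begin{equation}\label{flow}
u(x)=\phi^{-1}(x_3,\,0,\,\alpha x_1),\qquad -1\le\alpha\le1 .
\end{equation}
Up to an isometry and the unit of time, these are all the planar incompressible linear flows. Rigid rotation, simple shear and pure extension correspond to $\alpha=-1,0,1$. We construct the infinite dynamics for all times, and we show that its limit is governed by the parameter $\kappa=\alpha/\phi^2$.
\begin{itemize}
\item If $\kappa$ has a finite limit, in particular \emph{for the simple shear}, the system converges to a system of coalescing discs. Its size distribution does not solve \eqref{smol}--\eqref{kernel}, for any of the initial distributions we consider.
\item If $\kappa\to+\infty$, the size distribution converges for all times to the solution of \eqref{smol} with kernel $(1+\lim\alpha)K_0$.
\item If $\kappa\to-\infty$, no coagulation takes place in the limit.
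\end{itemize}
Thus Smoluchowski's equation fails in the flow for which it was proposed. It is restored, with the same kernel, by an extensional perturbation as weak as $\phi^2\ll\alpha\ll1$.

The reason for the failure is geometric. In a simple shear all velocities are parallel. During one mean free time a particle stays within a few radii of its streamline, and it can meet only the particles in a tube around it. The tube contains a bounded number of candidates, however small $\phi$ is, and these candidates also meet each other. Indeed, a compression along the streamlines turns the dilute spheres into discs of density one and leaves the flow unchanged. The effect is invisible when the obstacles do not interact, as in \cite{NV}.

\bigskip

The main technical difficulty is the growth of the radii. The kernel has homogeneity one, so an expansion in the number of collisions diverges after a finite time, and for the discs there is no independence to rely on. We use instead a deterministic fact: a large cluster can appear only near a region which was initially overdense. Together with a percolation argument, this gives global well-posedness uniformly in $\phi$. For $\kappa\to+\infty$ we must also exclude that a vanishing mass of huge clusters, correlated with the small ones, absorbs a positive mass. We do this by showing that the many possible histories of a small cluster average out, independently of where the huge clusters are.

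\bigskip

Coagulation equations have been derived from Brownian particles, see for instance \cite{LN,HR,YRH} and the survey \cite{Fe}. We know of no earlier derivation of \eqref{smol} for growing spheres in a steady flow, nor of a construction of the corresponding infinite dynamics. For elastic spheres, the Boltzmann equation was derived in \cite{La} and, for long times, in \cite{DHM}. The closest analogues of our negative result are Uchiyama's example for the Broadwell model \cite{U} and the work of Matthies and Theil \cite{MT}. The latter derive the kinetic equation for ballistic annihilation for all times, and show that it can fail for concentrated velocity distributions. A different limitation of the classical collision rate, which concerns pairs of particles in random flows, is discussed in \cite{AGMW}.

Several of our tools come from earlier work. Lemma \ref{lem:disp} extends the estimate on the displacement of the centre in the appendix of \cite{NV}. The selection of an intermediate scale in Section \ref{ssec:large} is in the spirit of \cite{AL}, and the renormalization in Section \ref{ssec:local} is that of Gou\'er\'e \cite{Go}. History trees for \eqref{smol} appear in \cite{J}, and the description of a spatial coagulation process by trees which avoid each other appears in \cite{AKLP}.

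As in \cite{Sm,NV}, the particles do not diffuse and do not disturb the flow. We assume that the initial volumes are bounded above and below. For the long time behaviour of the discs we obtain only an upper bound on the growth.

\bigskip

The paper is organized as follows. Section \ref{sec:model} contains the model and the statements. In Section \ref{sec:limit} we prove the kinetic limits. In Section \ref{sec:disc} we analyze the disc model and show that it violates \eqref{smol}. Section \ref{sec:WP}, which does not depend on the previous two, is devoted to global well-posedness. Three elementary lemmas are collected in the Appendix.

\section{The particle model and main results}\label{sec:model}

\subsection{The model}

Let $G$ be a probability measure supported in $[v_-,v_+]\subset(0,\infty)$, with $v_+=\max\operatorname{supp}G$ and mean $\bar v$. The initial centres form a Poisson process of intensity one in $\R^3$. They carry independent marks $v_i$ with law $G$, and the radii are $(\phi v_i)^{1/3}$. The volume fraction is therefore $\frac{4\pi}3\bar v\phi$. The centres move with the velocity \eqref{flow}. Two spheres which touch are replaced by one sphere with the total volume, placed at their centre of mass. Constants $c,C$ may depend on $G$.

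The change of variables $y=(\phi^{2/3}x_1,\phi^{-1/3}x_2,\phi^{-1/3}x_3)$ preserves volume. In the new variables
\[
\dot y=Ay:=(y_3,0,\kappa y_1),\qquad\kappa=\alpha/\phi^2,
\]
and a particle with mark $v=r^3$ is a translate of $rE_\phi$, where
\[
E_\phi=\{(\phi n_1,n_2,n_3):|n|\le1\}.
\]
This makes sense also for $\phi=0$, when the particles are discs orthogonal to the first axis. We call this case the \emph{disc model}. From now on the parameters are $\phi\ge0$ and $\kappa\in\R$, subject to $\alpha:=\kappa\phi^2\in[-1,1]$.

We use the Lagrangian coordinate $a=e^{-tA}y$. The centres are then at rest between collisions, and the shape of the particles at time $t$ is $\cE_t=e^{-tA}E_\phi$. We write $\omega=\{(a_i,v_i)\}$ for the initial configuration. For a finite set $I$ of particles let
\[
v_I=\sum_{i\in I}v_i,\qquad r_I=v_I^{1/3},\qquad a_I=\frac1{v_I}\sum_{i\in I}v_ia_i .
\]
Since the flow is linear, a body formed by the particles of $I$ has centre $a_I$, whatever its history. We say that two disjoint sets $I,J$ \emph{touch} at time $t$ if
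\begin{equation}\label{touch}
a_I-a_J\in(r_I+r_J)\cE_t .
\end{equation}

The \emph{evolution} of a finite configuration $\xi$ starts from the partition into singletons. As soon as two blocks touch, they are replaced by their union. If several pairs touch at the same time, we merge the pair with the smallest $|a_I-a_J|$ (ties have probability zero), and we repeat until no pair touches. This rule covers both initial overlaps and cascades. Every block $I$ which ever appears is called a \emph{cluster} of $\xi$. Its \emph{life} $[b_I,d_I]$ is the closed interval between its creation and its next merger, and may be a single point. We denote by $\cP_t(\xi)$ the partition after all the mergers at time $t$. The following observation is immediate from the rule.

\begin{lemma}\label{lem:restr}
Split the blocks present at some time into two groups. Until the first merger between the groups, each group undergoes the same mergers, in the same order and at the same times, as if the other were absent.
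\end{lemma}

A finite set $I$ is \emph{coalescent} if it is a cluster of its own evolution. By Lemma \ref{lem:restr} every cluster $I$ of any $\xi$ is coalescent, and $b_I$ depends only on $I$.

\begin{definition}\label{def:sol}
An evolution of $\omega$ is a family $(\cP_t)_{t\ge0}$ of partitions of $\omega$ into finite sets with the following property. For every $T$ and every finite union $\xi$ of blocks of $\cP_T$, the restriction of $\cP_t$ to $\xi$ is $\cP_t(\xi)$ for all $t\le T$. The clusters of $\omega$ are those born in these finite evolutions up to time $T$.
\end{definition}

The \emph{size distribution} $F_t=F_t^{\phi,\kappa}$ is the intensity of the volumes of the blocks of $\cP_t$. Let $V_i(t)$ be the volume of the block containing $i$. By translation invariance,
\begin{equation}\label{defF}
\int v\,\psi(v)F_t(dv):=\EE\sum_{I\in\cP_t,\ a_I\in[0,1]^3}v_I\psi(v_I)=\EE\sum_{a_i\in[0,1]^3}v_i\,\psi(V_i(t)).
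\end{equation}
By ergodicity, $F_t$ is also the almost sure limit of the empirical size distribution in large boxes.

Restrict the measure $\sum_k\frac1{k!}\prod_{i=1}^kda_i\,G(dv_i)$ to coalescent sets $J$ with $b_J\le t$. The result has the form $da_J\,Z_t(dJ)$, where $Z_t$ is a measure on sets centred at the origin. The Mecke formula for Poisson processes \cite{LP} gives
\begin{equation}\label{mecke}
\int\psi\,dF_t=\int\psi(v_J)\,\PP\big(J\in\cP_t(\omega\cup J)\big)\,Z_t(dJ).
\end{equation}

\subsection{Kinematics of binary collisions}

Let $\rho>0$. We call $s>0$ an \emph{entrance time} of $\Delta\in\R^3$ if $\Delta\in\rho\cE_s$, but $\Delta\notin\rho\cE_{s'}$ for $s'<s$ close to $s$. On the unit sphere the normal component of $(n_3,0,\alpha n_1)$ is $(1+\alpha)n_1n_3$, and $\int_{S^2}(n_1n_3)_-\,dn=\frac43$. The area formula then shows that the points with an entrance time $s$ are parametrized, counting multiplicity, by
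\begin{equation}\label{flux}
\Delta=\rho\,e^{-sA}(\phi n_1,n_2,n_3),\qquad d\Delta=\tfrac43(1+\alpha)\rho^3\,ds\,\fm(dn),
\end{equation}
where $\fm(dn)=\frac34(n_1n_3)_-\,dn$ is a probability measure on $S^2$. For $\rho=r_I+r_J$ the prefactor is $(1+\alpha)K_0(v_I,v_J)$. The formula also holds for $\phi=0$, since $(n_1n_3)_-\,dn$ projects onto $|n_3|\,dn_2\,dn_3$. If $\phi>0$ and $\alpha\ge0$, the squared distance between two points moved by \eqref{flow} is convex in time. In that case the times at which \eqref{touch} holds form an interval.

We will often enclose the particles in boxes. Let $h>0$ satisfy
\begin{equation}\label{hcond}
\phi\le h,\qquad|\kappa|h^2\le1,
\end{equation}
and set $Q=[-h,h]\times[-1,1]^2$, $Q_t=e^{-tA}Q$. For the norm with unit ball $Q$ we have $\|A\|\le1/h$. Hence
\begin{equation}\label{box}
\cE_s\subset Q_s\subset e^{|s-t|/h}Q_t,\qquad|Q_t|=8h .
\end{equation}

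\subsection{Main results}

For $K=(1+\alpha_0)K_0$ with $\alpha_0\in[0,1]$ we have $K(v,w)\le\frac{32}3(v+w)$. For such kernels, \eqref{smol} has a unique global measure solution $f_t$ with $f_0=G$, and it conserves mass \cite[Theorem 2.1]{N}. We write $\|\mu\|=\int v\,|\mu|(dv)$. The existence of $F_t$ is part of Theorem \ref{th:WP} below.

\begin{theorem}\label{th:limit}
Let $(\phi,\kappa)$ run through a sequence with $\phi>0$ and $\phi\to0$, and let $T>0$ be arbitrary.
\begin{itemize}
\item[i)] If $\kappa\to\kappa_0\in\R$, then $\sup_{t\le T}\|F^{\phi,\kappa}_t-F_t^{0,\kappa_0}\|\to0$.
\item[ii)] If $\kappa\to+\infty$ and $\alpha\to\alpha_0$, then $\sup_{t\le T}\|F^{\phi,\kappa}_t-f_t\|\to0$, where $f$ solves \eqref{smol} with kernel $(1+\alpha_0)K_0$.
\item[iii)] If $\kappa\to-\infty$, then $\sup_{t\ge0}\|F_t^{\phi,\kappa}-G\|\to0$.
\end{itemize}
\end{theorem}

The second result says that the limit in i) is not Smoluchowski's.

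\begin{theorem}\label{th:fail}
Let $F_t=F_t^{0,\kappa}$ with $\kappa\in\R$, and let $f$ solve \eqref{smol} with kernel $K_0$.
\begin{itemize}
\item[i)] For every $G$, the set $W=(2v_+,3v_+]$ satisfies $\lim_{t\downarrow0}F_t(W)/f_t(W)<1$.
\item[ii)] If $G=\delta_1$, the limits $\gamma_k=\lim_{t\downarrow0}F_t(\{k\})/f_t(\{k\})$ exist and do not depend on $\kappa$. Moreover $0.96<\gamma_3<0.98$, $\gamma_k<1$ for all $k\ge3$, and $\gamma_k\le Ce^{-ck}$ with $c>0$.
\end{itemize}
\end{theorem}

Passing to subsequences in the two theorems, we obtain the exact range of validity of the classical theory.

\begin{corollary}
Let $\phi\to0$ and $\alpha\to0$. The size distribution converges, for every $t\ge0$, to the solution of \eqref{smol}--\eqref{kernel} if and only if $\alpha/\phi^2\to+\infty$. In particular this convergence fails in the simple shear flow.
\end{corollary}

The last result concerns the system at a fixed volume fraction.

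\begin{theorem}\label{th:WP}
There is $\phi_*=\phi_*(G)>0$ such that, for $0\le\phi\le\phi_*$ and $|\kappa|\phi^2\le1$, almost every $\omega$ has a unique evolution. For every $\bar\kappa$ there is $C=C(G,\bar\kappa)$ such that, if $|\kappa|\le\bar\kappa$,
\begin{equation}\label{growth}
\int_{\{v>u\,e^{C(1+t)}\}}v\,F_t(dv)\le Ce^{-u}\qquad\text{for all }t\ge0,\ u\ge1 .
\end{equation}
\end{theorem}

The evolution is the limit of finite ones, in the following sense. We denote by $B_R$ the Euclidean ball of radius $R$ centred at the origin.

\begin{proposition}\label{prop:local}
Given $T,\bar\kappa,R,\ep>0$ there is $R'$ such that, for all $\phi\le\phi_*$ and $|\kappa|\le\bar\kappa$, the following holds with probability at least $1-\ep$. The clusters which are born up to time $T$ and contain a particle of $B_R$ are the same for all finite $\xi$ with $\omega\cap B_{R'}\subset\xi\subset\omega$, and they are those of $\omega$.
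\end{proposition}

By the Mecke formula, the almost sure stabilization which follows from Proposition \ref{prop:local} holds also for $\omega\cup J$, for almost every finite $J$. We may therefore apply Lemma \ref{lem:restr} to the two groups $\omega$ and $J$.

\section{Proof of the kinetic limit (Theorem \ref{th:limit})}\label{sec:limit}

\subsection{The probability of meeting a cluster}

Let $\Lambda_M(t)=\int_{\{v>M\}}v\,F_t(dv)$. By \eqref{defF} this is nondecreasing in $t$, and $\Lambda_0=\bar v$. The next bound requires no information on correlations.

\begin{lemma}\label{lem:window}
Assume \eqref{hcond}, and let $a\in\R^3$, $L\ge1$, $M\ge0$, $0\le s\le t$. The probability that some cluster $J$ with $v_J>M$ satisfies $a_J-a\in Lr_J\cE_u$, at a time $u\in[s,t]$ of its life, is at most
\[
CL^3(t-s+h)\Lambda_M(t).
\]
\end{lemma}

\begin{proof}
Cover $[s,t]$ by at most $1+(t-s)/h$ intervals $[u'-h,u']$ with $u'\in[s,t]$. Suppose that $u$ lies in one of them, and let $J'\in\cP_{u'}$ contain $J$. By Lemma \ref{lem:disp} and \eqref{box}, $a_{J'}-a\in(L+6)e\,r_{J'}Q_{u'}$. The expected number of such blocks with $v_{J'}>M$ is at most $8h(7eL)^3\Lambda_M(u')$.
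\end{proof}

\subsection{The cases $\kappa\to\kappa_0$ and $\kappa\to-\infty$}

\begin{lemma}\label{lem:cont}
Fix $\kappa_0\in\R$ and $t_*\ge0$. For almost every finite $\xi$, the partition $\cP_t(\xi)$ is constant for $(\phi,\kappa,t)$ near $(0,\kappa_0,t_*)$.
\end{lemma}

\begin{proof}
For distinct unordered pairs $\{I,J\}$ of disjoint subsets, the linear forms $a_I-a_J$ are not proportional. Hence, for almost every $\xi$ and $\kappa=\kappa_0$, the curves $s\mapsto e^{sA}(a_I-a_J)$ cross the plane $y_1=0$ transversally and away from the rim of $(r_I+r_J)E_0$. The crossing times are distinct from each other and from $0,t_*$. For nearby parameters and on a bounded time interval, each crossing through the disc becomes a nonempty set of touching times close to it, and no other touching times appear. So the same mergers occur in the same order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit} i) and iii)]
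For i) it suffices to consider times $t\to t_*$ along the sequence. By Proposition \ref{prop:local}, up to probability $2\ep$, the clusters of the particles in $[0,1]^3$ can be computed from $\omega\cap B_{R'}$ for both $(\phi,\kappa)$ and $(0,\kappa_0)$. By Lemma \ref{lem:cont} the two results at time $t$ agree with probability tending to one. We conclude by \eqref{defF}.

For iii) let $h=|\kappa|^{-1/2}\ge\phi$. The flow is a rotation in the variables $(y_1/h,y_3)$, so $\cE_t\subset E_h$ for all $t$. By Lemma \ref{lem:disp}, a cluster of $k$ particles which contains $i$ lies in $a_i+12(kv_+)^{1/3}E_h$. This set has volume at most $Ckh$. The mass density of the particles which ever merge is therefore at most $\bar v\sum_{k\ge2}(Ckh)^{k-1}/(k-1)!=O(h)$.
\end{proof}

\subsection{The case $\kappa\to+\infty$: trees and good configurations}

In the rest of this section $h=\kappa^{-1/2}\to0$, $K=(1+\alpha_0)K_0$, and $T$ is fixed. The symbols $o(1)$ and $\limsup$ refer to the sequence of parameters. Note that $\phi/h=\sqrt\alpha\le1$.

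\subsubsection{Geometric estimates}

Set $y^\pm=y_3\pm y_1/h$ and $H(y)=|y^+y^-|$. Then $(e^{tA}y)^\pm=e^{\pm t/h}y^\pm$. So $H$ is invariant under the flow, and $H\le\rho^2$ on $\rho\cE_t$ for every $t$.

An \emph{impact vector} of radius $\rho$ at time $s$ is the vector $\Delta$ in \eqref{flux}, with $n$ distributed according to $\fm$. We have
\begin{equation}\label{impact}
\Delta^\pm=\rho\,e^{\mp s/h}(n_3\pm\sqrt\alpha\,n_1).
\end{equation}
The variables $n_3\pm\sqrt\alpha\,n_1$ have densities bounded uniformly in $\alpha$, because the uniform measure on $S^2$ has uniform projections. The interval during which $\Delta\in\rho\cE_t$ has length at most $h\log(2/|n_3+\sqrt\alpha\,n_1|)$, which tends to zero in probability.

\begin{lemma}\label{lem:geo}
Let $\Delta,\Delta'$ be independent impact vectors with radii $\rho,\rho'$ at times $s,s'$, and let $\lambda,\lambda'\ne0$ and $\eta>0$. For all $d\in\R^3$:
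\begin{itemize}
\item[i)] $\PP\big(H(\lambda\Delta+d)<\eta^2\lambda^2\rho^2\big)\le C\eta$;
\item[ii)] $\PP\big(H(\lambda\Delta+\lambda'\Delta'+d)<\eta^2|\lambda\lambda'|\rho\rho'e^{|s-s'|/h}\big)\le C\eta$;
\item[iii)] for fixed $L$, $\int_0^T\PP\big(H(\Delta+d)\le L\big)ds\to0$, uniformly for $H(d)\ge\eta$ and $\rho$ in compact subsets of $(0,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{impact}, for either sign and any $d$,
\[
\PP\big(|(\lambda\Delta+d)^\pm|<\eta|\lambda|\rho e^{\mp s/h}\big)\le C\eta .
\]
This gives i). For ii) let $s\le s'$. We apply the bound to the $+$ component conditionally on $\Delta'$, and to the $-$ component conditionally on $\Delta$.

For iii), both numbers $|(e^{sA}d)^\pm|$ are at most $R$ only for $s$ in a set of measure at most $h\log_+(R^2/\eta)$. For any other $s$, one component of $e^{sA}(\Delta+d)$ has modulus at least $R-2\rho$. The other has modulus at least $\rho R^{-1/2}$ with probability $1-CR^{-1/2}$. Let $h\to0$ and then $R\to\infty$.
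\end{proof}

\subsubsection{Trees and test families}

A \emph{tree} $\theta$ is either a leaf carrying a volume, or a pair of trees joined at a time $s$ with a direction $n$, written $[\theta_1,\theta_2;s,n]$. The volume of a node is the sum of the volumes of its leaves, and $v_\theta$ is that of the root. A node lives from its own time ($0$ for leaves) to the time of its parent ($T$ for the root). We define measures $z_t$ on trees recursively by
\[
z_t=G+\frac12\int_0^tds\iiint K(v_{\theta_1},v_{\theta_2})\,\delta_{[\theta_1,\theta_2;s,n]}\,z_s(d\theta_1)\,z_s(d\theta_2)\,\fm(dn).
\]
They are finite on $\{v_\theta\le M\}$, since $v_->0$.

A tree is \emph{placed} at a point as follows. The centre of the root is that point, and every internal node is the centre of mass of its two children $I_e,J_e$. The difference $\Delta_e=a_{I_e}-a_{J_e}$ is given by \eqref{flux} with $\rho=r_{I_e}+r_{J_e}$ and with the time and direction of the node.

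A \emph{segment} $\sigma$ consists of a centre $a_\sigma$, a volume $v_\sigma=r_\sigma^3$ and a life $[b_\sigma,d_\sigma]\subset[0,T]$. A \emph{family} $\cA$ is a finite set of segments. It does not interact with $\omega$. A cluster \emph{hits} $\sigma$ if they touch at a time which belongs to both lives. Let $\chi_t(\cA)$ be the indicator that no cluster of $\omega$ hits $\cA$ up to time $t$, and set
\[
p_t(\cA)=\EE\,\chi_t(\cA),\qquad q_t(\cA)=\exp\Big(-\sum_{\sigma\in\cA}\int_{[b_\sigma,d_\sigma]\cap[0,t]}\ell_s(v_\sigma)\,ds\Big),
\]
where $\ell_s(v)=\int K(v,w)f_s(dw)$. Our aim is to prove that $p_t-q_t\to0$.

A family is \emph{$\eta$-separated} if $H(a_\sigma-a_{\sigma'})\ge\eta$ for $\sigma\ne\sigma'$. We denote by $\fA(N,\eta)$ the set of $\eta$-separated families with at most $N$ segments and volumes in $[v_-,N]$. A placed tree $\theta$ is a family, with one segment per node. We write $\theta^\circ$ for this family without the root. To \emph{attach} $\theta$ to $\sigma$ with parameters $(s,n)$ means to place it at $a_\sigma+\Delta$, with $\Delta$ given by \eqref{flux} for $\rho=r_\sigma+v_\theta^{1/3}$.

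Let $\cQ^+(\mu)$ denote the gain term of \eqref{smol}. Both $f_t$ and the image of $q_tz_t$ under $\theta\mapsto v_\theta$ solve
\[
\mu_t=e^{-\int_0^t\ell_u\,du}\,G+\int_0^te^{-\int_s^t\ell_u\,du}\,\cQ^+(\mu_s)\,ds .
\]
This equation determines $\mu_t$ on $\{v\le kv_-\}$ by induction on $k$. Therefore
\begin{equation}\label{treerep}
\int\psi\,df_t=\int\psi(v_\theta)\,q_t(\theta)\,z_t(d\theta).
\end{equation}

\begin{lemma}\label{lem:trees}
Fix $M,N,\eta$, and consider only trees and sets of volume at most $M$. Trees are measured by $z_T$, and attachment parameters by $ds\,\fm(dn)$ with $s\le T$.
\begin{itemize}
\item[i)] Outside a set of measure $o(1)$, the leaves of a placed tree form a coalescent set whose clusters are the nodes, born at the prescribed times. The measure $Z_T$ and the image of $z_T$ differ by $o(1)$ in total variation.
\item[ii)] Attach $\theta$ to $\sigma\in\cA\in\fA(N,\eta)$. Outside a set of measure $o(1)$, uniformly in $\cA$, no node of $\theta$ ever touches a segment of $\cA$, except for the root and $\sigma$.
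\item[iii)] Consider the families $\theta$, $\cA\cup\theta$ as in ii), and $\theta_1^\circ\cup\theta_2^\circ$ for two trees placed at the same point. They are $\eta'$-separated outside a set whose measure tends to zero as $\eta'\to0$, uniformly in $h$ and $\cA$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix the shape of a binary tree and the volumes of its leaves. The centre of the root and the vectors $\Delta_e$ are linear coordinates for the positions of the leaves, with Jacobian one. The difference of the centres of two distinct nodes is a combination of the $\Delta_e$ with at least one nonzero coefficient. For disjoint sets of leaves $I,J$, the form $a_I-a_J$ has at least two nonzero coefficients unless $\{I,J\}=\{I_e,J_e\}$ for some $e$. Indeed, a multiple of this form determines $\{I,J\}$ through the signs of its coefficients in the variables $a_i$.

If the leaves merge along this shape by time $T$, then $I_e$ and $J_e$ touch before $T$ for every $e$. Touching at time $0$ has measure $O(\phi)$. Otherwise we parametrize each $\Delta_e$ by \eqref{flux}. Outside a set of measure $o(1)$, the touching intervals of the pairs $(I_e,J_e)$ are disjoint, and by Lemma \ref{lem:geo} ii) no other pair of disjoint subsets ever touches. In that case the leaves merge along the given shape exactly when the entrance times increase towards the root, and the mergers occur at these times. Summing over shapes, with a factor $\frac12$ for the order of the children of each node, we obtain i).

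In ii), the difference between the centres of a node other than the root and of a segment contains both $\Delta$ and some $\Delta_e$. So Lemma \ref{lem:geo} ii) applies. For the root and $\sigma'\ne\sigma$ we use Lemma \ref{lem:geo} iii). In iii), every difference of centres not internal to $\cA$ contains an impact vector, and we use Lemma \ref{lem:geo} i). In all cases we integrate over times and volumes by dominated convergence.
\end{proof}

\subsubsection{Good configurations}

We say that $\omega$ is \emph{good} for $(\cA,t)$ if no cluster hits a segment of $\cA$ at time $t$, or at an earlier time which is an endpoint of the life of either of them.

\begin{lemma}\label{lem:good}
Suppose that $\lim_{M\to\infty}\limsup\Lambda_M(t_*)=0$. Then $\omega$ is good for $(\cA,t)$ with probability $1-o(1)$, uniformly for $t\le t_*$ and for families with at most $N$ segments of volume at most $N$.
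\end{lemma}

\begin{proof}
A hit at a given time has probability $O(h)$, by Lemma \ref{lem:window} with $M=0$. Suppose that $J$ hits $\sigma$ at a time $s>0$ at which $J$ is born or dies. By Lemma \ref{lem:disp}, a cluster $J'\supset J$ born at time $s$ satisfies $a_{J'}-a_\sigma\in(7r_{J'}+r_\sigma)\cE_s$. Let $M\ge N$. The expected number of coalescent sets with this property and $v_{J'}\le M$ is $O(\phi)$, because $b_{J'}$ is translation invariant and $|\cE_s|=\frac{4\pi}3\phi$. By Lemma \ref{lem:window}, the case $v_{J'}>M$ has probability at most $C(N,T)\Lambda_M(t_*)$.
\end{proof}

Let $\theta$ be a placed tree as in Lemma \ref{lem:trees} i), and add its leaves to $\omega$. Let $\mathcal N_t$ be the event that no merger joins them to $\omega$ up to time $t$. Then
\begin{equation}\label{sandwich}
\chi_t(\theta)\le\one_{\mathcal N_t}\le\chi_t(\theta)+\one_{\{\omega\text{ is not good for }(\theta,t)\}} .
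\end{equation}
The first inequality follows from Lemma \ref{lem:restr}. For the second, on $\mathcal N_t$ a hit at a time $s\le t$ interior to both lives would give two touching blocks of $\cP_s(\omega\cup\theta)$, which is impossible.

\subsection{Rigorous derivation: induction in time}

We say that the property $(S_{t_0})$ holds if
\begin{equation}\label{S}
\lim_{M\to\infty}\limsup\Lambda_M(t_0)=0\qquad\text{and}\qquad\sup_{t\le t_0}\ \sup_{\cA\in\fA(N,\eta)}|p_t(\cA)-q_t(\cA)|\to0\quad\text{for all }N,\eta .
\end{equation}
The property $(S_0)$ holds. Its first part follows from \eqref{growth}, since $\cP_0$ does not depend on $\kappa$. Its second part follows from Lemma \ref{lem:window}.

\begin{proposition}\label{prop:step}
There is $\delta=\delta(G,T)>0$ such that $(S_{t_0})$ implies $(S_{t_1})$ for $t_1=\min(t_0+\delta,T)$.
\end{proposition}

\begin{proof}
Let $g_t$ be the image under $\theta\mapsto v_\theta$ of $q_{t\wedge t_0}z_t$, and let $\bar g$ be the image of $q_{t_0}(\theta^\circ)z_{t_1}(d\theta)$. Decomposing at the root, we find that $g_t=f_t$ for $t\le t_0$ and
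\begin{equation}\label{defg}
g_t=f_{t_0}+\int_{t_0}^t\cQ^+(g_s)\,ds\quad(t_0\le t\le t_1),\qquad\bar g=G+\int_0^{t_1}\cQ^+(g_s)\,ds .
\end{equation}
In particular $g_t\le\bar g$. By Lemma \ref{lem:exp} there are $\beta,C_T>0$, independent of $t_0$ and of small $\delta$, such that
\begin{equation}\label{expg}
\int v\,e^{\beta v}\,\bar g(dv)\le C_T .
\end{equation}

\emph{Step 1: no mass escapes to large sizes.} Fix $M\ge v_+$. Consider a particle counted in $\Lambda_M(t_1)$ but not in $\Lambda_M(t_0)$. At some time in $(t_0,t_1]$ it belongs to a cluster $I$ with $v_I\le M$ which merges with a cluster $J$, and $v_I+v_J>M$. We estimate the mass density of such particles by the Mecke formula, Lemmas \ref{lem:trees} and \ref{lem:good}, and \eqref{sandwich} at time $t_0$.

If $v_J\le M$, the set $I\cup J$ has volume in $(M,2M]$ and has not merged with the rest of the system up to time $t_0$. By $(S_{t_0})$ and Lemma \ref{lem:trees} iii), this case contributes at most
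\[
\int_{\{M<v_\theta\le2M\}}v_\theta\,p_{t_0}(\theta)\,z_{t_1}(d\theta)+o(1)\le\int_{\{v>M\}}v\,d\bar g+o(1).
\]

If $v_J>M$, we remove $I$ and translate so that $a_I=0$. By Lemma \ref{lem:restr}, $J$ is a cluster of the remaining configuration. So the event $\mathcal H$ of Lemma \ref{lem:window} occurs, with $a=0$, $L=2$ and time interval $[t_0,t_1]$. This event does not depend on $I$. Hence this case contributes at most
\[
\EE[\one_{\mathcal H}Y]+o(1),\qquad Y=\int_{\{v_\theta\le M\}}v_\theta\,\chi_{t_0}(\theta^\circ)\,z_{t_1}(d\theta),
\]
where the trees are placed at the origin. We have discarded the root in order to make $Y$ concentrate. Indeed,
\[
\EE Y^2=\iint_{\{v_{\theta_1},v_{\theta_2}\le M\}}v_{\theta_1}v_{\theta_2}\,p_{t_0}(\theta_1^\circ\cup\theta_2^\circ)\,z_{t_1}(d\theta_1)\,z_{t_1}(d\theta_2).
\]
By $(S_{t_0})$ and Lemma \ref{lem:trees} iii) we may replace $p_{t_0}$ by $q_{t_0}$ in $\EE Y$ and $\EE Y^2$. Since $q_{t_0}$ is multiplicative, $Y\to\int_{\{v\le M\}}v\,d\bar g$ in $L^2$. Thus $\EE[\one_{\mathcal H}Y]\le C_T\PP(\mathcal H)+o(1)$, although $\mathcal H$ and $Y$ are not independent.

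Adding the two cases and using Lemma \ref{lem:window},
\[
\Lambda_M(t_1)\le\Lambda_M(t_0)+\int_{\{v>M\}}v\,d\bar g+CC_T\,\delta\,\Lambda_M(t_1)+o(1).
\]
If $CC_T\delta\le\frac12$, this proves the first part of $(S_{t_1})$. In particular Lemma \ref{lem:good} now applies up to time $t_1$.

\smallskip
\emph{Step 2: a hierarchy for $p_t$.} Let $\cA\in\fA(N,\eta)$, $t\in[t_0,t_1]$ and $M\ge N$. All errors in this step are uniform in $\cA$ and $t$. Let $X$ be the number of pairs $(J,\sigma)$, with $J\subset\omega$, $v_J\le M$ and $\sigma\in\cA$, such that:
\begin{itemize}
\item[--] $J$ starts to touch $\sigma$ at an entrance time $s\in(t_0,t]\cap(b_\sigma,d_\sigma)$;
\item[--] $J$ is a block of the partition just before $s$;
\item[--] $\cA$ has not been hit before $s$.
\end{itemize}
If $X\ge1$, then $\chi_{t_0}(\cA)-\chi_t(\cA)=1$. The converse holds if $\omega$ is good for $(\cA,t)$ and no cluster larger than $M$ hits $\cA$ up to time $t$, for then the first hit occurs at an entrance time.

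Entrance times of disjoint sets are almost surely distinct. So $X\le N$, and $X\ge2$ requires one set $J$ to touch two segments. This has probability $o(1)$ by Lemma \ref{lem:geo} iii). Using Lemmas \ref{lem:window} and \ref{lem:good} we obtain
\[
|p_{t_0}(\cA)-p_t(\cA)-\EE X|\le C(N,T)\Lambda_M(t_1)+o(1).
\]

We compute $\EE X$ by the Mecke formula. We parametrize $a_J-a_\sigma$ by \eqref{flux}, and replace $J$ by a tree $\theta$ attached to $\sigma$, using Lemma \ref{lem:trees} i). By Lemma \ref{lem:trees} ii) we may assume that the nodes of $\theta$ do not touch $\cA$ before time $s$. The remaining conditions say that $J$ does not merge with $\omega$ before $s$, and that the clusters of $\omega$ do not hit $\cA$ before $s$. As in \eqref{sandwich}, their indicator equals $\chi_s(\cA\cup\theta)$ whenever $\omega$ is good for $(\cA\cup\theta,s)$. Therefore
\begin{equation}\label{hier}
p_{t_0}(\cA)-p_t(\cA)=\sum_{\sigma\in\cA}\int_{[t_0,t]\cap[b_\sigma,d_\sigma]}ds\iint_{\{v_\theta\le M\}}K(v_\sigma,v_\theta)\,p_s(\cA\cup\theta)\,z_s(d\theta)\,\fm(dn)+\mathcal R_M,
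\end{equation}
with $\lim_{M\to\infty}\limsup\sup_{\cA,t}|\mathcal R_M|=0$. By \eqref{treerep}, $q$ satisfies \eqref{hier} as well, with a remainder having the same property.

\smallskip
\emph{Step 3: uniqueness.} Let $\ep_t(u;N,\eta)$ be the supremum of
\[
|p_s(\cA)-q_s(\cA)|\,/\,q_{t_0}(\cA)
\]
over $s\in[t_0,t]$ and over the families $\cA\in\fA(N,\eta)$ whose living segments have total volume at most $u$ at almost every time. Set $\ep_t(u)=\sup_{N,\eta}\limsup\ep_t(u;N,\eta)$. These functions are monotone in $t$ and $u$. On $\fA(N,\eta)$ the denominator is bounded below. Also $0\le q_s\le q_{t_0}$ and $0\le p_s\le p_{t_0}=q_{t_0}+o(1)$. Hence $\ep_t(u)\le1$.

We subtract the two versions of \eqref{hier} and divide by $q_{t_0}(\cA)$. If $\cA\cup\theta$ is $\eta'$-separated, then for some $N'=N'(N,M)$
\[
|p_s(\cA\cup\theta)-q_s(\cA\cup\theta)|\le\ep_s(u+v_\theta;N',\eta')\,q_{t_0}(\cA)\,q_{t_0}(\theta).
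\]
Moreover $K(v,w)\le Cvw$ for $v,w\ge v_-$, and the image of $q_{t_0}z_s$ is $g_s\le\bar g$. We take the $\limsup$ by Fatou's lemma, then let $\eta'\to0$ by Lemma \ref{lem:trees} iii), and finally let $M\to\infty$. This gives
\[
\ep_t(u)\le Cu\int_{t_0}^tds\int w\,\ep_s(u+w)\,\bar g(dw).
\]
We iterate $k$ times and use $x^k/k!\le\beta^{-k}e^{\beta x}$ together with \eqref{expg}:
\[
\ep_{t_1}(u)\le\frac{(C\delta)^k}{k!}\int(u+w_1+\dots+w_k)^k\prod_{j=1}^kw_j\,\bar g(dw_j)\le e^{\beta u}\Big(\frac{CC_T\delta}{\beta}\Big)^k .
\]
For $\delta<\beta/(CC_T)$ we conclude that $\ep_{t_1}\equiv0$, which is the second part of $(S_{t_1})$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{th:limit} ii)]
Finitely many applications of Proposition \ref{prop:step} give $(S_T)$. Let $|\psi|\le1$ be supported in $[0,M]$. By \eqref{mecke}, \eqref{sandwich}, Lemmas \ref{lem:trees} and \ref{lem:good}, and \eqref{treerep},
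\[
\int\psi\,dF_t=\int\psi(v_\theta)\,p_t(\theta)\,z_t(d\theta)+o(1)=\int\psi\,df_t+o(1),
\]
uniformly in $\psi$ and $t\le T$. The volumes larger than $M$ are controlled by the first part of $(S_T)$ and by Lemma \ref{lem:exp}.
\end{proof}

\section{Analysis of the disc model (Theorem \ref{th:fail})}\label{sec:disc}

\subsection{Short time asymptotics}

Let $\phi=0$. Simultaneous collisions then occur only for a null set of configurations. Dividing $y_1$ and the time by $t$ leaves the discs unchanged and replaces $\kappa$ by $\kappa t^2$. Denote by $\mu_k$ the distribution of $v_J$ under the $k$-particle part of $Z_1$, for $\kappa=0$. By Lemma \ref{lem:cont} and dominated convergence, the $k$-particle part of $Z_t$ has volume distribution $t^{k-1}(\mu_k+o(1))$ in total variation, as $t\downarrow0$. The domination comes from Lemma \ref{lem:disp}, which confines $J$ to a bounded set.

By Lemma \ref{lem:window} with $h=t$ and Lemma \ref{lem:restr}, the probability in \eqref{mecke} is $1-O(t)$. Let $\bar\mu_k$ be the distribution of $v_\theta$ under the $k$-leaf part of $z_1$, for $K=K_0$. By \eqref{mecke} and \eqref{treerep}, on bounded sets of volumes,
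\begin{equation}\label{short}
F_t=\sum_kt^{k-1}(\mu_k+o(1)),\qquad f_t=\sum_kt^{k-1}(\bar\mu_k+o(1)),
\end{equation}
and both sums are finite. By \eqref{flux}, $\mu_k=\bar\mu_k$ for $k=1,2$.

\subsection{Clusters of three particles}

Let $\kappa=0$. Suppose that particles $1,2$ merge at time $s$, and that the resulting disc meets particle $3$ at time $u\in(s,1)$. Then
\[
a_1-a_2=(-s\zeta_3,\zeta_2,\zeta_3),\qquad a_3-a_{\{1,2\}}=(-u\zeta_3',\zeta_2',\zeta_3'),
\]
with $|\zeta|\le r_1+r_2$ and $|\zeta'|\le r_{\{1,2\}}+r_3$. The Lebesgue measure becomes $|\zeta_3||\zeta_3'|\,d\zeta\,d\zeta'\,ds\,du$. The measure $\bar\mu_3$ counts all these parameters, whose total measure is $\frac12K_0(v_1,v_2)K_0(v_1+v_2,v_3)$. The measure $\mu_3$ counts only those for which particle $3$ meets neither $1$ nor $2$ before time $s$.

Let $\lambda=v_2/(v_1+v_2)$. The first coordinate of $e^{tA}(a_3-a_1)$ is $\zeta_3'(t-u)-\lambda\zeta_3(t-s)$. Comparing its signs at $t=0$ and $t=s$, we see that $3$ meets $1$ before time $s$ exactly when
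\begin{equation}\label{blocked}
0<\frac{\zeta_3'}{\lambda\zeta_3}<\frac su\qquad\text{and}\qquad|\zeta'-\lambda\zeta|\le r_1+r_3,
\end{equation}
up to a null set. For all volumes, \eqref{blocked} holds on a set of positive measure. The set $W$ is not charged by $\mu_1,\mu_2$, while $G^{\otimes3}(v_1+v_2+v_3\in W)>0$. Hence $\mu_3(W)<\bar\mu_3(W)$, and \eqref{short} gives Theorem \ref{th:fail} i).

Now let $G=\delta_1$. The events that $3$ meets $1$ and that it meets $2$ require opposite signs of $\zeta'_3/\zeta_3$, and they have the same measure. The ratio $s/u$ is uniform on $(0,1)$. Therefore
\[
1-\gamma_3=\frac2{K_0(1,1)K_0(2,1)}\int_{|\zeta|\le2}d\zeta\int_{0<\zeta_3'/\zeta_3<\frac12}|\zeta_3||\zeta_3'|\Big(1-\frac{2\zeta_3'}{\zeta_3}\Big)L\,d\zeta_3',
\]
where $L$ is the length of the set of $\zeta_2'$ with $|\zeta'|\le1+2^{1/3}$ and $|\zeta'-\zeta/2|\le2$. Clearly $L\le4$. In the domain of integration, $|\zeta_3'|$, $|\zeta_3'-\zeta_3/2|$ and $|\zeta_2/2|$ are at most $1$, so $L\ge2+\sqrt3-1>2.7$.

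With $L$ replaced by $1$ the double integral equals $\frac1{24}\int_{|\zeta|\le2}|\zeta_3|^3d\zeta=\frac{32}{45}$. Since $164<K_0(1,1)K_0(2,1)<165$, we obtain $0.02<1-\gamma_3<0.04$.

\subsection{Large clusters}

For $G=\delta_1$ write $\mu_k=c_k\delta_k$ and $\bar\mu_k=\bar c_k\delta_k$, so that $\gamma_k=c_k/\bar c_k$ by \eqref{short}. A coalescent set of $k$ particles is the union of two coalescent sets, born earlier, which meet at its birth time. By \eqref{flux} and scaling,
\begin{equation}\label{rec}
c_k\le\frac12\sum_{j=1}^{k-1}\frac{K_0(j,k-j)}{k-1}\,c_jc_{k-j},\qquad\bar c_k=\frac12\sum_{j=1}^{k-1}\frac{K_0(j,k-j)}{k-1}\,\bar c_j\bar c_{k-j},
\end{equation}
with $c_1=\bar c_1=1$. Since $c_3<\bar c_3$, induction gives $c_k<\bar c_k$ for all $k\ge3$. Lemma \ref{lem:seq} gives $c_k\le Ce^{-ck}\bar c_k$. This completes the proof of Theorem \ref{th:fail}.\qed

\begin{remark}
The failure cannot be repaired by changing the kernel. Suppose that $F_t$ solved \eqref{smol} for all $G$ with some polynomially bounded kernel $K$. The first order terms in \eqref{short}, for $G=\delta_1$ and $G=\frac12(\delta_1+\delta_2)$, would force $K=K_0$ at $(1,1)$ and $(1,2)$. This would give $\gamma_3=1$.
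\end{remark}

\section{Global well-posedness (Theorem \ref{th:WP})}\label{sec:WP}

The proof has two ingredients. We first show that large coalescent sets are rare, and then that the dependence on far away particles does not percolate. Define $h_0$ by $8(e-1)67^3\,\bar v\,h_0=\frac12$. Throughout this section
\[
\phi\le h_0,\qquad h=\min(h_0,|\kappa|^{-1/2}),\qquad D=2e .
\]
Then \eqref{hcond} holds.

\subsection{Large clusters come from overdense regions}\label{ssec:large}

\begin{proposition}\label{prop:large}
Let $N\ge0$ be an integer, $L\ge1$ and $R\ge D^N$. The probability that $\omega$ contains a coalescent set $I$ with $b_I\le Nh$, $r_I\ge R$ and a particle in $LQ$ is at most
\[
C^{N+1}L^3\exp(-cD^{-3N}R^3),
\]
where $c,C$ depend only on $G$. Moreover, every coalescent set with $b_I\le Nh$ satisfies $I\subset a_I+6e^Nr_IQ$.
\end{proposition}

\begin{proof}
The last statement follows from Lemma \ref{lem:disp} and \eqref{box}.

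Give each cluster $J$ of the evolution of $I$ the index $k(J)=\lceil b_J/h\rceil\le N$. Choose $J$ maximizing $r_JD^{-k(J)}$, and let $k=k(J)$. Then $r_J\ge D^{-N}r_I$, and every cluster inside $J$ with index $l$ has radius at most $D^{l-k}r_J$.

Follow the increasing chain of clusters from a particle $i\in J$ up to $J$. By Lemma \ref{lem:disp} and \eqref{box}, the mergers of index $l$ displace the centre by a vector in $6D^{l-k}r_J\,e^{1+k-l}Q_{kh}$. Summing over $l\le k$ we get
\begin{equation}\label{dense}
J\subset a_J+33\,r_JQ_{kh}.
\end{equation}
The constant does not depend on $N$. So a box of volume $Chr_J^3$ contained the mass $r_J^3$ initially.

Let $\rho=2^jD^{-N}R$, with $j\ge0$, be such that $\rho\le r_J<2\rho$. Tile the space by translates of $\rho Q_{kh}$. By \eqref{dense}, the tile containing $a_J$, dilated by a factor $67$ about its centre, carries mass at least $\rho^3$. We have $e^{v/v_+}-1\le(e-1)v/v_+$ for $v\le v_+$. By the exponential Chebyshev inequality, for a given tile this has probability at most
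\[
\exp\Big(-\frac{\rho^3}{v_+}+\frac{(e-1)\bar v}{v_+}\,8h(67\rho)^3\Big)\le e^{-\rho^3/(2v_+)} .
\]
Finally $a_J\in(L+12e^Nr_I)Q\subset e^N(L+24(eD)^N\rho)Q_{kh}$ and $\rho\ge1$. So at most $C^{N+1}L^3$ tiles are possible. We conclude by summing over $k$ and $j$.
\end{proof}

\subsection{The evolution is local with probability one}\label{ssec:local}

\begin{proof}[Proof of Proposition \ref{prop:local}]
All the estimates below are uniform for $|\kappa|\le\bar\kappa$, because $h$ is then bounded above and below. Let $\epsilon(L)$ be the probability that some coalescent set with $b_I\le T$ and diameter at least $L$ meets $B_{100L}$. By Proposition \ref{prop:large}, $\epsilon(L)\to0$ as $L\to\infty$.

For $\Theta\subset[0,T]$, join two particles of $\omega$ if they belong to a coalescent set $I\subset\omega$ with $b_I\in\Theta$. We call the connected components of this graph the \emph{$\Theta$-components}. They are defined without reference to the evolution of $\omega$. In every finite $\xi\subset\omega$, a merger at a time in $\Theta$ takes place inside one $\Theta$-component.

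\smallskip
\emph{Step 1: renormalization.} Let $\pi(L)$ be the probability that $B_L$ is joined to the complement of $B_{8L}$ by a chain of such sets, each of diameter at most $L$. This event depends only on $\omega\cap B_{9L}$.

Suppose that the event occurs at scale $10L$, and that the event defining $\epsilon(L)$ does not. Up to its exit from $B_{80L}$, the chain uses sets of diameter at most $L$. So it visits the shells $20L\le|a|\le21L$ and $60L\le|a|\le61L$. Cover each shell by a bounded number of balls of radius $L$ centred in it. Two translates of the event at scale $L$ then occur, and they depend on disjoint regions. Hence, for a universal constant $C_0$,
\[
\pi(10L)\le C_0\,\pi(L)^2+\epsilon(L).
\]
Fix a power $L_0$ of $10$ such that $\epsilon(L)\le1/(4C_0)$ for $L\ge L_0$. Suppose that
\begin{equation}\label{seed}
\pi(L_0)\le1/(2C_0).
\end{equation}
Then \eqref{seed} propagates to all $L=10^jL_0$, and $\pi(10L)\le\frac12\pi(L)+\epsilon(L)$. So $\pi(L)\to0$ along these scales. With probability at least $1-\pi(L)-\epsilon(L)$, the $\Theta$-components which meet $B_L$ lie in $B_{10L}$.

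\smallskip
\emph{Step 2: the condition \eqref{seed}.} For $\Theta=\{0\}$ the flow plays no role. We may take $T=0$ and $\kappa=0$, so that $L_0$ depends only on $G$. An edge requires two particles to touch at time $0$, whence $\pi(L_0)\le CL_0^3\phi$. This defines $\phi_*(G)\le h_0$.

Now let $\Theta=(s,s+\tau]$. If $b_I\in\Theta$, consider the first merger at time $b_I$ in the evolution of $I$. It shows that $b_I$ is an entrance time for two disjoint subsets of $I$. We count the pairs of disjoint subsets of $\omega\cap B_{9L_0}$, with $k$ and $l$ particles, that have an entrance time in $\Theta$. We integrate first over one particle of the first set and use \eqref{flux}. The expected number is at most
\[
\frac{|B_{9L_0}|^{k+l-1}}{k!\,l!}\Big(\frac{kv_+}{v_-}\Big)^3C(k+l)\,\tau .
\]
The sum over $k,l$ is $C(L_0)\tau$. So \eqref{seed} holds for some $\tau=\tau(G,T,\bar\kappa)>0$, uniformly in $s$ and $\phi$.

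\smallskip
\emph{Step 3: induction over time slices.} Divide $[0,T]$ into $\Theta_0=\{0\}$ and consecutive half-open intervals $\Theta_1,\dots,\Theta_N$ of length at most $\tau$. Let $L\ge R$ be a large power of $10$, and put $L_j=10^{N-j}L$ and $R'=10^{N+1}L$. With probability at least $1-\ep$, for every $j\le N$ the $\Theta_j$-components which meet $B_{L_j}$ lie in $B_{10L_j}$.

On this event we claim that the history of the particles in $B_{L_j}$, up to the end of $\Theta_j$, is the same for all finite $\xi$ with $\omega\cap B_{R'}\subset\xi\subset\omega$. Let $\mathcal K$ be the $\Theta_j$-component of such a particle. The blocks which meet $\mathcal K$ at the beginning of the slice do not depend on $\xi$. For $j=0$ they are singletons, and for $j\ge1$ this is the induction hypothesis. Those not contained in $\mathcal K$ do not merge during the slice. Those contained in $\mathcal K$ merge only with each other, so by Lemma \ref{lem:restr} they evolve as if they were alone. This proves the claim, and $j=N$ gives the statement for finite $\xi$. The identification with the clusters of $\omega$ is given by the construction that follows.
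\end{proof}

\subsection{End of the proof of Theorem \ref{th:WP}}

By the previous argument, almost surely, for every particle $i$ and every $T$, the history of $i$ up to time $T$ is the same in all sufficiently large finite $\xi\subset\omega$. We define $\cP_t$ by these stable histories. A finite union of blocks of $\cP_T$ is a union of blocks of $\cP_T(\xi)$ for large $\xi$. By Lemma \ref{lem:restr} it evolves as if it were alone, so Definition \ref{def:sol} is satisfied.

Conversely, given any evolution of $\omega$, there are finite unions of its blocks at time $T$ which contain any prescribed finite set. Hence it coincides with the one we have constructed.

Finally let $N=\lceil t/h\rceil$ and $R^3=u\,e^{C(1+t)}$. By \eqref{defF} and the Cauchy--Schwarz inequality, the left-hand side of \eqref{growth} is at most a constant times the square root of the probability in Proposition \ref{prop:large}, with $L$ such that $[0,1]^3\subset LQ$. For $C=C(G,\bar\kappa)$ large this gives \eqref{growth}.\qed

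\appendix
\section{Technical results}

The first lemma controls the displacement of the centre in a sequence of mergers.

\begin{lemma}\label{lem:disp}
If $I$ and $J$ merge at time $s$, then $a_{I\cup J}-a_I\in6(r_{I\cup J}-r_I)\cE_s$. Consequently, let $I\subset I'$ be clusters, and let $\mathcal C$ be a symmetric convex set containing $\cE_s$ at the times of the mergers leading from $I$ to $I'$. Then $a_{I'}-a_I\in6r_{I'}\mathcal C$.
\end{lemma}

\begin{proof}
Let $R=r_{I\cup J}$. We have $a_{I\cup J}-a_I=v_JR^{-3}(a_J-a_I)\in2v_JR^{-2}\cE_s$, and $v_J=R^3-r_I^3\le3R^2(R-r_I)$. The second statement follows by a telescoping sum.
\end{proof}

The second lemma provides exponential moments.

\begin{lemma}\label{lem:exp}
For every $T$ there are $\beta,C_T,\delta_0>0$ such that $\int v\,e^{\beta v}df_t\le C_T$ for $t\le T$, and \eqref{expg} holds whenever $0\le t_0\le t_1\le T$ and $t_1-t_0\le\delta_0$.
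\end{lemma}

\begin{proof}
Let $b=\frac{32}3$, so that $K\le b(v+w)$. The moments $m_k$ of $f_t$ satisfy
\[
\dot m_k\le b\sum_{j=1}^{k-1}\binom kjm_{j+1}m_{k-j} .
\]
They are finite, by the same inequality for the test functions $\min(v,M)^k$ and Gronwall's lemma. For $\Psi(t,\beta)=\sum_{k=2}^N\beta^km_k/k!$ we get $\partial_t\Psi\le b(\Psi+\bar v\beta)\partial_\beta\Psi$. Along $\beta(t)=\beta_0e^{-2b\bar vt}$, the function $\Psi$ does not increase as long as $\Psi\le\bar v\beta$. Initially $\Psi\le C\beta_0^2<\bar v\beta(T)$ if $\beta_0$ is small. Letting $N\to\infty$, we find $\beta_1,C_1>0$ with $\int e^{\beta_1v}df_t\le C_1$ on $[0,T]$.

For $t\ge t_0$ let $\Phi(t,\beta)=\int_{\{v\le M\}}e^{\beta v}dg_t$. By \eqref{defg}, $\partial_t\Phi\le b\,\Phi\,\partial_\beta\Phi$. Hence $\Phi\le C_1$ along $\beta=\beta_1-2bC_1(t-t_0)$. With $\delta_0=\beta_1/(4bC_1)$ and $M\to\infty$ we obtain $\int e^{\beta_1v/2}dg_t\le C_1$ for all $t\le t_1$. Inserting this in the formula for $\bar g$ gives the result with $\beta=\beta_1/4$.
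\end{proof}

The last lemma shows that a loss in one term of \eqref{rec} lowers the exponential growth rate.

\begin{lemma}\label{lem:seq}
Let $c_k,\bar c_k\ge0$ satisfy \eqref{rec}, with $c_1=\bar c_1=1$ and $c_3<\bar c_3$. Then $c_k\le Ce^{-ck}\bar c_k$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $w(j,k)=K_0(j,k-j)/(k-1)$. Then $\frac43\le w\le11$, and $w(j,k)\to\frac43$ as $k\to\infty$ for fixed $j$. Comparison with the Catalan recursion gives $\bar c_k\le22^k$. Also $\bar c_{j+l}\ge\frac23\bar c_j\bar c_l$. By Fekete's lemma, $\bar c_k^{1/k}\to1/x$ for some $x\in(0,\infty)$.

We claim that $\frac43\sum_j\bar c_jx^j\le1$. Otherwise $\frac43\sum_{j\le j_0}\bar c_jy^j\ge1$ for some $j_0$ and some $y<x$. Since $\bar c_k\ge\frac43\sum_{j\le j_0}\bar c_j\bar c_{k-j}$ for $k>2j_0$, the sequence $\bar c_ky^k$ would be bounded below, a contradiction.

As $c_j\le\bar c_j$, with strict inequality for $j=3$, we have $\frac43\sum_jc_jx^j\le1-3\ep$ for some $\ep\in(0,\frac13)$. Choose $j_0$ with $\sum_{j>j_0}c_jx^j<\ep^2/44$. Then choose $k_0>2j_0$, and finally $y>x$ close to $x$, so that
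\[
\sum_{j\le j_0}\,\sup_{k>k_0}w(j,k)\,c_jy^j\le1-\ep,\qquad\sum_{j_0<k\le k_0}c_ky^k\le\frac{\ep^2}{44}.
\]
Let $S_N=\sum_{j_0<k\le N}c_ky^k$. From $c_k\le\sum_{j\le k/2}w(j,k)c_jc_{k-j}$ we obtain, for $N>k_0$,
\[
S_N\le\frac{\ep^2}{44}+(1-\ep)S_{N-1}+11S_{N-1}^2 .
\]
By induction $S_N\le\ep/22$. Thus $c_k\le Cy^{-k}$ with $y>x$, and the lemma follows.
\end{proof}

\end{document}
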